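\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath, amsfonts, amssymb, amsthm}
\usepackage[utf8]{inputenc}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{propo}{Proposition}[section]
\newtheorem{defin}{Definition}[section]
\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\vi}{\vskip 0.1in \noindent}
\title[Diffeomorphism groups fail Property A]{Diffeomorphism Groups fail Property A\\ and Coarse Embeddability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We construct a finitely generated group that does not embed coarsely into Hilbert space, but acts faithfully by volume preserving $C^\infty$-diffeomorphisms on every manifold of dimension at least two, and by $C^1$-diffeomorphisms on the interval and the circle. In particular, groups of diffeomorphisms of compact manifolds need not have Property A. The starting point is our second result, an elementary construction of a non-exact group which is residually a finite $2$-group. It makes no use of small cancellation theory. The step from non-exactness to non-embeddability uses Elek's theorem on uniformly locally amenable graphs.
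\end{abstract}
\maketitle

\section{Introduction}
Four notions are needed to explain the result and its proof: Property A, Uniform Local Amenability, Coarse Embeddability and Triangular Groups. Cayley graphs have edges $\{x,xs\}$, so word metrics are left-invariant.

\subsection{Property A}
We work with the description of Yu's Property A \cite{Yu} as weighted hyperfiniteness, see \cite{ET,Sako}.
\begin{defin}\label{defA}
A graph of bounded degree has {\bf Property A} if for every $\eps>0$ there is $D$ with the following property. From every finite subgraph with nonnegative vertex weights, one can remove vertices carrying at most an $\eps$-fraction of the total weight so that all remaining components have at most $D$ vertices.
\end{defin}
\noindent
A finitely generated group has Property A if its Cayley graph has it. This is equivalent to the exactness of its reduced $C^*$-algebra \cite{Oz}. Property A passes from $\Gamma$ to $\Gamma/N$ whenever $N$ is amenable. Indeed, $C^*_r(\Gamma/N)$ is then a quotient of $C^*_r(\Gamma)$, and quotients of exact algebras are exact \cite[Section 9.4]{BO}.

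The first non-exact groups are due to Gromov \cite{Gromov}. Osajda found examples containing expanders isometrically \cite{Os1} and, using the theorems of Agol and Wise, residually finite examples \cite{Os2}. All the constructions in the literature that we know of go back to graphical small cancellation theory.

\subsection{Uniform Local Amenability}
This condition comes from Brodzki, Niblo, \v{S}pakula, Willett and Wright \cite{ULA}.
\begin{defin}
A graph of bounded degree is {\bf uniformly locally amenable} if for every $\eps>0$ there is $n$ such that every nonempty finite subgraph $W$ has a nonempty set $U$ of at most $n$ vertices which is left by at most $\eps|U|$ edges of $W$.
\end{defin}
\noindent
Elek \cite{Elek} proved that such graphs have Property A. Thus a non-exact group always contains finite subgraphs in which all small sets expand.

\subsection{Coarse Embeddability}
\begin{defin}
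A finitely generated group is {\bf coarsely embeddable} if it has a $1$-Lipschitz map $f$ into a Hilbert space such that $\|f(x)-f(y)\|\to\infty$ as $d(x,y)\to\infty$.
\end{defin}
\noindent
Property A implies coarse embeddability, which in turn implies the Novikov conjecture \cite{Yu,STY}. Guentner, Higson and Weinberger \cite{GHW} showed that all linear groups have Property A.

\subsection{Triangular Groups}
A group is {\bf residually $2$} if its homomorphisms to finite $2$-groups separate its elements. For an integer $x$, write $\bar x\in\F$ for its parity. Let $T_N$ be the group of all maps $g:\Z^N\to\Z^N$ of the form
$$g(x)_i=x_i+\phi_i(\bar x_1,\dots,\bar x_{i-1}),\qquad \phi_i:\F^{\,i-1}\to\Z\,.$$
\begin{defin}
A finitely generated group is {\bf triangular} if it embeds into a direct product $\prod_{i=1}^\infty T_{N_i}$.
\end{defin}
\noindent
The group $T_N$ acts on each set $(\Z/2^l\Z)^N$ through a finite $2$-group, and it preserves the lexicographic order of $\Z^N$. Hence triangular groups are residually $2$ and left-orderable.

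\subsection{The main theorem}
It is natural to ask whether the theorem of Guentner, Higson and Weinberger extends from matrices to diffeomorphisms of compact manifolds. Groups of homeomorphisms and diffeomorphisms of the circle are on Ozawa's list of groups whose exactness was unknown \cite{OzICM}. Gong, Wu and Yu \cite{GWY} proved the Novikov conjecture for geometrically discrete groups of volume preserving diffeomorphisms, and suggested that Hilbert space is not an adequate model for the large-scale geometry of diffeomorphism groups. To our knowledge, no non-exact group of diffeomorphisms of a compact manifold has been exhibited so far. We prove the following.
\begin{theorem}\label{main}
There is a finitely generated group $G$ which is not coarsely embeddable, and hence does not have Property A, such that
\begin{enumerate}
\item on every manifold of dimension at least $2$ with a volume form, $G$ acts faithfully by volume preserving $C^\infty$-diffeomorphisms supported in a ball;
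\item on the interval $[0,1]$ and on the circle, $G$ acts faithfully by orientation preserving $C^1$-diffeomorphisms.
\end{enumerate}
In both cases the generators may be taken arbitrarily close to the identity.
\end{theorem}
\noindent
The group $G$ will be triangular. To find it, we need a non-exact group with enough quotients that are finite $2$-groups. The construction of \cite{Os2} does not provide this, and we give a different one.
\begin{propo}\label{res2}
There is a finitely generated residually $2$ group without Property A.
\end{propo}
\noindent
The proof uses only a first moment estimate and sums along paths in a tree. Sections \ref{secres}, \ref{seclift} and \ref{secsmooth} already give non-exact groups of diffeomorphisms. Sections \ref{secext} and \ref{secwr} upgrade non-exactness to non-embeddability.

\section{Residually 2 groups may fail Property A}\label{secres}
As in \cite{Gromov,Os2}, we place randomly labelled finite graphs of large girth in a Cayley graph. Such graphs obstruct Property A by Willett \cite{Willett}. The idea of replacing them by finite covers in order to retain finite quotients is Osajda's \cite{Os2}. Our covers are iterated homology covers, as in \cite{AGS}, and making subgroups finite in a residually $2$ group is in the spirit of Golod \cite{Golod}. The new point is Lemma \ref{chain}, which produces the finite quotients directly, by a variant of the Magnus expansion \cite{Magnus}.

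Let $F$ be the free group of rank $2^{10}$, let $\Sigma$ be the set of its $2^{11}$ generators and inverse generators, and let $\cT$ be its Cayley tree. Words are always reduced. We write $K^*$ for the normal core of a subgroup $K\leq F$, and call $K$ {\bf open} if $F/K^*$ is a finite $2$-group. For a group $P$, let $\Phi(P)$ be the subgroup generated by the squares. If $P$ is finitely generated, then $P/\Phi^d(P)$ is a finite $2$-group for every $d$. We will use the following observation.
\begin{itemize}
\item[$(*)$] Let $P\leq F$ preserve a subtree $C$ of $\cT$, and let $f:V(C)\to\F$ have $P$-invariant increments along the edges. Then $f$ is $\Phi(P)$-invariant.
\end{itemize}
Indeed, $f(hx)-f(x)$ does not depend on $x$, and as a function of $h$ it is a homomorphism $P\to\F$.

Let $K$ be an open subgroup consisting of words of even length. Suppose that $A$ assigns a $2^7$-element subset $A(xK)\subset\Sigma$ to each left coset of $K$. Let $\cT_A$ be the spanning subgraph of $\cT$ whose edges are the $\{x,xs\}$ with
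\begin{equation}\label{edge}
s\in A(xK)\quad\text{and}\quad s^{-1}\in A(xsK)\,.
\end{equation}
Left multiplication by $K^*$ fixes every coset $xK$, so it preserves $\cT_A$. The quotient $H=K^*\backslash\cT_A$ is a finite graph of degree at most $2^7$, possibly with multiple edges. It is a spanning subgraph of $K^*\backslash\cT$, the Cayley graph of $F/K^*$. A word is {\bf readable} in $H$ if it labels a path of $H$, or equivalently of $\cT_A$.

A {\bf copy} of $H$ is a left translate $C$ of a component of $\cT_A$. Let $\Pi_C$ be the stabilizer of $C$ in $K^*$. It is isomorphic to the fundamental group of a component of $H$, so it is finitely generated, and $\Pi_{gC}=g\Pi_Cg^{-1}$. A map $f$ defined on $F$ has {\bf depth at most $d$ on $C$} if
$$f(hx)=f(x)\quad\text{for all } x\in V(C),\ h\in\Phi^d(\Pi_C)\,.$$

We will construct open subgroups $K_1\geq K_2\geq\dots$, graphs $H_m$ associated with pairs $(K_m,A_m)$, and integers $0=L_0<L_1<\dots$. They are chosen in the order $K_1,H_1,L_1,K_2,\dots$. The subgroup $K_1$ consists of all words of even length, and $L_m>L_{m-1}$ is any integer with
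\begin{equation}\label{L}
2^{L_m}\geq 2^{m+8}\,|V(H_m)|\,.
\end{equation}
Put $d_j=L_1+\dots+L_j$. A word is {\bf $m$-good} if for no $1\leq j\leq m$ does it have a subword of length $L_j$ readable in $H_j$. Our requirements are these.
\begin{itemize}
\item[(a)] For every $j$, the map $x\mapsto xK_m$ has depth at most $d_j$ on every copy of $H_j$.
\item[(b)] For every $j$ and every copy $C$ of $H_j$, we have $\Phi^{2d_j}(\Pi_C)\leq K_m^*$.
\item[(c)] $K_m$ contains no nonempty $(m-1)$-good word of length at most $L_{m-1}$.
\item[(d)] $H_m$ has a connected subgraph $H'_m$ with $|E(H'_m)|\geq 3|V(H'_m)|$, in which all readable words are $(m-1)$-good.
\end{itemize}
For $j\geq m$, conditions (a) and (b) hold automatically, since then $\Pi_C\leq K_j^*\leq K_m^*$. In particular, $K_1$ satisfies (a), (b) and (c).

\begin{lemma}\label{random}
If $K_m$ satisfies {\rm (c)}, then $A_m$ can be chosen so that {\rm (d)} holds.
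\end{lemma}
\begin{proof}
Choose the sets $A_m(xK_m)$ uniformly and independently, and let $\nu=|F/K_m^*|$. The two cosets in (\ref{edge}) are distinct, so each of the $2^{10}\nu$ edges of $K_m^*\backslash\cT$ is in $H_m$ with probability $2^{-8}$. The expected number of edges of $H_m$ is $4\nu$.

Call a word minimal if it is not $(m-1)$-good, but all its proper subwords are. Such a word has length $L_j$ and is readable in $H_j$, for some $j<m$. For a given $j$ there are at most $|V(H_j)|\,2^{7L_j}$ of them. Consider a path in $\cT$ with such a label. By (c), its $L_j-1$ interior vertices lie in distinct cosets of $K_m$. If the path is in $\cT_{A_m}$, then the set assigned to each of these cosets contains two prescribed distinct letters. This has probability at most $2^{-8(L_j-1)}$. By (\ref{L}), the expected number of paths of $H_m$ with a minimal label is at most
$$\nu\sum_{j<m}|V(H_j)|\,2^{8-L_j}\leq\nu\,.$$
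Delete one edge from each such path. For some outcome at least $3\nu$ edges remain. Every word that is not $(m-1)$-good contains a minimal one, so a suitable component of the remaining graph satisfies (d).
\end{proof}

\begin{lemma}\label{chain}
Suppose that $K_j,H_j,L_j$ have been chosen for $j\leq m$, and that $K_m$ satisfies {\rm (a)} and {\rm (b)}. Then some open subgroup $K_{m+1}\leq K_m$ satisfies {\rm (a)}, {\rm (b)} and {\rm (c)}.
\end{lemma}
\begin{proof}
Let $w=s_1\cdots s_n$ be an $m$-good word with $1\leq n\leq L_m$, and put $w_i=s_1\cdots s_i$. The {\bf level} $\ell(i)$ of an index $1\leq i\leq n$ is the least $\ell$ with $n-i<d_\ell$. So the last $L_1$ indices have level $1$, the preceding $L_2$ have level $2$, and so on, and all levels are at most $m$. An {\bf $i$-edge} is an edge $\{x,xs_i\}$ of $\cT$ such that
$$xK_{\ell(i)}=w_{i-1}K_{\ell(i)}\quad\text{and}\quad xs_iK_{\ell(i)}=w_iK_{\ell(i)}\,.$$
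We define functions $f_0,\dots,f_n:F\to\F$. Let $f_0\equiv 1$. For $i\geq1$, let $f_i(1)=0$, let $f_i$ change by $f_{i-1}(x)$ across each $i$-edge $\{x,xs_i\}$, and let it be constant across all other edges. Put $f_w=f_n$.

\vi
{\bf Step 1.} {\it We have $f_w(1)=0$ and $f_w(w)=1$.}

We show by induction that $f_i(w_t)=0$ for $t<i$, and $f_i(w_i)=1$. Suppose that one of the first $i-1$ edges of the path of $w$ is an $i$-edge $\{x,xs_i\}$. Then $x\neq w_{i-1}$, since $w$ is reduced. So $x=w_t$ with $t<i-1$, and $f_{i-1}(x)=0$. Hence $f_i$ vanishes at $w_0,\dots,w_{i-1}$. The next edge is an $i$-edge, across which $f_i$ changes by $f_{i-1}(w_{i-1})=1$.

\vi
{\bf Step 2.} {\it Let $j\leq m$ and let $C$ be a copy of $H_j$. On $C$, every $f_i$ has depth at most $2d_j$, and $f_w$ has depth at most $d_j$.}

Call $i$ idle if $i=0$ or $C$ contains no $i$-edge. Then $f_i$ is constant on $C$. We claim that among any $L_j$ consecutive indices of level at least $j$, one is idle. Indeed, $C\subset g\cT_{A_j}$ for some $g$. By (\ref{edge}), whether $\{x,xs\}$ belongs to $g\cT_{A_j}$ depends only on $xK_j$, $s$ and $xsK_j$. So if $\ell(i)\geq j$ and $C$ contains an $i$-edge, then $\{w_{i-1},w_i\}$ is an edge of $g\cT_{A_j}$. This cannot happen for $L_j$ consecutive indices, because $w$ is $m$-good.

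By $(*)$, if $f_{i-1}$ and $x\mapsto xK_{\ell(i)}$ have depth at most $d$ on $C$, then $f_i$ has depth at most $d+1$. The map $x\mapsto xK_{\ell(i)}$ has depth at most $d_j$ by (a), and it has depth $0$ if $\ell(i)\leq j$.

If $\ell(i)\geq j$, there is an idle index in the interval $(i-L_j,i]$. Therefore $f_i$ has depth at most $d_j+L_j\leq 2d_j$. For the other indices, let $i_0=0$ if $n\leq d_j$, and otherwise let $i_0$ be an idle index among the $L_j$ indices of level $j$. The indices after $i_0$ have level at most $j$, they include all indices of level less than $j$, and there are at most $d_j$ of them. So $f_i$ has depth at most $d_j$ for all $i\geq i_0$, in particular for $i=n$.

\vi
{\bf Step 3.} Let $K_{m+1}$ be the subgroup of those $y\in K_m$ for which $f_w(gy)=f_w(g)$ for all $g\in F$ and all words $w$ as above. Condition (c) follows from Step 1.

The group $K_m^*$ preserves the set of $i$-edges. By $(*)$ and induction, $f_i$ is invariant under left multiplication by $\Phi^i(K_m^*)$. For normal subgroups of $F$, left and right invariance are the same. So $K_{m+1}$ contains $\Phi^{L_m}(K_m^*)$, and it is open.

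Let $C$ be a copy of $H_j$, where $j\leq m$. To check (a), let $x\in V(C)$ and $h\in\Phi^{d_j}(\Pi_C)$. The element $y=x^{-1}hx$ is in $K_m$. Given $g\in F$, put $u=gx^{-1}$. Then $g$ is a vertex of the copy $uC$, and $gy=(uhu^{-1})g$ with $uhu^{-1}\in\Phi^{d_j}(\Pi_{uC})$. By Step 2, $f_w(gy)=f_w(g)$. Hence $y\in K_{m+1}$, that is, $hxK_{m+1}=xK_{m+1}$.

To check (b), let $h\in\Phi^{2d_j}(\Pi_C)$. Then $h\in K_m^*$, so $h$ preserves the set of $i$-edges of the whole tree. If $f_{i-1}$ is invariant under left multiplication by $h$, then $f_i(hx)-f_i(x)$ is constant on $F$. By Step 2 it vanishes on $C$, so $f_i$ is invariant as well. Thus every $f_w$ is left invariant under all the groups $\Phi^{2d_j}(\Pi_C)$. As $C$ runs over the copies of $H_j$, these groups generate a normal subgroup of $F$, which is therefore contained in $K_{m+1}^*$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{res2}]
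The group $\Gamma=F/\bigcap_m K_m^*$ is residually $2$. Suppose that it has Property A. Let $D$ correspond to $\eps=1/64$ in Definition \ref{defA}, and choose $m$ with $L_{m-1}\geq D$. Let $C$ be a component of $\cT_{A_m}$ covering the component of $H_m$ that contains $H'_m$. Let $X$ be the preimage of $H'_m$ in the finite cover $\Phi^{2d_m}(\Pi_C)\backslash C$. Then $|E(X)|\geq3|V(X)|$.

By (b), the group $\Phi^{2d_m}(\Pi_C)$ is trivial in $\Gamma$. So there is a label preserving map $p$ from $X$ to the Cayley graph of $\Gamma$. Give each vertex $\gamma$ of $p(X)$ the weight $|p^{-1}(\gamma)|$, and let $Y$ be the set removed in Definition \ref{defA}. The set $p^{-1}(Y)$ meets at most $2^7|V(X)|/64=2|V(X)|$ edges. Hence $X\setminus p^{-1}(Y)$ has at least $|V(X)|$ edges. It contains a cycle, and therefore a non-backtracking path of length $D$.

The $D+1$ vertices of this path are mapped into a set of size at most $D$, so two of them have the same image. By (d), we get a nonempty $(m-1)$-good word of length at most $L_{m-1}$ which is trivial in $\Gamma$. This contradicts (c).
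\end{proof}

\section{Triangular groups may fail Property A}\label{seclift}
Let $Q$ be a group of order $2^N$. Choose a chain $Q=P_0>P_1>\dots>P_N=1$ of subgroups, each of index $2$ in the previous one. Their left cosets form a rooted binary tree on which $Q$ acts. Label the two children of each vertex by $0$ and $1$. This identifies $Q$ with $\F^N$ in such a way that each left translation has the form $x_i\mapsto x_i+\phi_i(x_1,\dots,x_{i-1})$. Regarding the values of $\phi_i$ as the integers $0$ and $1$, we lift this translation to an element of $T_N$.

Now let $\Lambda$ be a residually $2$ group with a finite generating set $S$. Choose homomorphisms $q_i:\Lambda\to Q_i$ onto groups of order $2^{N_i}$ that separate the elements of $\Lambda$. For $s\in S$, let $\tilde s\in\prod_i T_{N_i}$ be the sequence of the lifts of the elements $q_i(s)$. The {\bf lift} of $\Lambda$ is the triangular group $\tilde\Lambda$ generated by the $\tilde s$.

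\begin{lemma}\label{lift}
Reduction modulo $2$ gives a surjection $\tilde\Lambda\to\Lambda$ with abelian kernel.
\end{lemma}
\begin{proof}
Reduction modulo $2$ is a homomorphism on each $T_N$, and $\Lambda$ acts faithfully on the disjoint union of the $Q_i$. So $\tilde s\mapsto s$ extends to a surjection. An element of the kernel preserves each parity class of each $\Z^{N_i}$ and acts on it by a translation. Any two such elements commute.
\end{proof}
\noindent
Property A passes to quotients by abelian normal subgroups. Applying the lemma to the group of Proposition \ref{res2}, we obtain the following.
\begin{propo}\label{trinonA}
There is a triangular group without Property A.
\end{propo}

\section{The failure of Property A leads to a non-embeddable group}\label{secext}
\begin{propo}\label{ext}
Let $\Gamma$ be a finitely generated, left-orderable, residually $2$ group without Property A. Then $\Gamma$ is a quotient of a finitely generated residually $2$ group $\Lambda$ which is not coarsely embeddable.
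\end{propo}
\noindent
The group $\Lambda$ will be a central extension of a lamplighter group, of the kind introduced by Hall \cite{Hall}. Fix a left-invariant order on $\Gamma$ and a Cayley graph of degree $\Delta$, and let $B_n$ be the ball of radius $n$ around $1$. At most $\Delta^{2n}$ connected sets of size $n$ contain a given vertex, as one sees by walking around a spanning tree. Fix $k$ with $2^k\geq2\Delta^2$.

Let $V$ be the space of finitely supported functions $\Gamma\to\F^k$, and let $V_U$ consist of those supported in $U$. A function $\Theta$ from $\Gamma$ to the $k\times k$ matrices over $\F$ defines a translation invariant bilinear form
$$b_\Theta(a,c)=\sum_{u,v\in\Gamma}a(u)^{\top}\,\Theta(u^{-1}v)\,c(v)\,.$$
For a bilinear form $b$ and a finite set $U$, let $\beta(b,U)$ be the proportion of those $c\in V_U$ for which $b(a,c)=0$ for all $a\in V_U$.

\begin{lemma}\label{forms}
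There are integers $0=n_0<n_1<\dots$ and functions $\Theta_1,\Theta_2,\dots$, each factoring through a finite $2$-group quotient of $\Gamma$, with the following properties, where $b_m=b_{\Theta_m}$.
\begin{enumerate}
\item $\Theta_m$ vanishes on $B_{n_{m-1}}$, but not on $B_{n_m}$.
\item If $b\in b_m+\mathrm{span}(b_1,\dots,b_{m-1})$, then $\sum_U\beta(b,U)\leq\frac1{2m}$, where $U$ runs over the connected sets of size $n_m$ containing a given vertex.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that the first $m-1$ functions are chosen. Let $r=|B_{n_{m-1}}|$ and let $n$ be large. Let $\Theta$ be zero on $B_{n_{m-1}}$ and have independent uniform entries on the rest of $B_n$. Extend it to $\Gamma$ through a finite $2$-group quotient which is injective on $B_n$.

Fix $b'\in\mathrm{span}(b_1,\dots,b_{m-1})$, a connected set $U\ni1$ of size $n$, and $0\neq c\in V_U$. The condition that $(b_\Theta+b')(\cdot,c)$ vanishes on $V_U$ consists of $kn$ equations. The equation indexed by $u\in U$ and $1\leq i\leq k$ prescribes the $i$-th coordinate of $\sum_v\Theta(u^{-1}v)c(v)$.

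Let $v_0$ be the largest element of the support of $c$, and pick $j$ with $c(v_0)_j=1$. List the equations in increasing order of $u^{-1}v_0$. The equation $(u,i)$ involves the entry $\Theta(u^{-1}v_0)_{ij}$. No earlier equation does, because the order is left-invariant. This entry is random except for at most $r$ values of $u$. So all the equations hold with probability at most $2^{-k(n-r)}$.

Allowing also for $c=0$, the expectation of $\beta(b_\Theta+b',U)$ is at most $2^{1+kr-kn}$. The expected sum over all $U$ and $b'$ is at most $2^{m+kr}\Delta^{2n}2^{-kn}\leq2^{m+kr-n}$. For large $n=n_m$ some outcome $\Theta_m$ satisfies (2) at the vertex $1$, and by invariance at every vertex. Since $\Gamma$ is infinite, such sets $U$ exist, and $\beta(b_m,U)<1$ shows that $\Theta_m$ does not vanish on $B_{n_m}$.
\end{proof}

Let $Z$ be the $\F$-vector space with basis $z_1,z_2,\dots$. Let $N=V\times V\times Z$ with the product
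$$(a,c,z)(a',c',z')=\Big(a+a',\ c+c',\ z+z'+\sum_m b_m(a',c)z_m\Big)\,.$$
The sum is finite by (1). The group $N$ is locally finite, and $\Gamma$ acts on it by translating $a$ and $c$. Put $\Lambda=N\rtimes\Gamma$. The subgroup $Z$ is central in $\Lambda$. Write $X^a=(a,0,0)$ and $Y^c=(0,c,0)$. The {\bf lamps at $v$} are the $2k$ involutions $X^a$ and $Y^a$, where $a$ runs over the standard basis of $V_{\{v\}}$. They are the conjugates by $v$ of the lamps at $1$.

By (1), the commutator of two suitable lamps is $z_m$ times a product of earlier $z_i$. Hence $\Lambda$ is generated by the generators of $\Gamma$ and the lamps at $1$.

Suppose that $\Theta_m$ factors through a finite $2$-group quotient $Q$ of $\Gamma$. Sum $a$ and $c$ over the fibres of $\Gamma\to Q$, and keep only the $m$-th coordinate of $Z$. This defines a homomorphism from $\Lambda$ onto the finite $2$-group built in the same way over $Q$. As $m$ and $Q$ vary, these maps separate the elements of $\Lambda$. So $\Lambda$ is residually $2$.

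The next lemma is an uncertainty principle. Passing to the tensor square, as we do here and below, is a standard way of removing a central character.
\begin{lemma}\label{unc}
Let $U$ be finite and let $b$ be a bilinear form on $V_U$. Let $a\mapsto X^a$ and $c\mapsto Y^c$ be representations of $V_U$ by orthogonal operators on a real Hilbert space, such that $Y^cX^a=(-1)^{b(a,c)}X^aY^c$. Then every unit vector $\xi$ satisfies
$$\E_{a,c\in V_U}\langle X^aY^c\xi,\xi\rangle^2\leq\beta(b,U)\,.$$
\end{lemma}
\begin{proof}
The operator $P=\E_c\,Y^c\otimes Y^c$ is an orthogonal projection commuting with the flip of the two factors. For $\eta=X^a\xi$, the Cauchy--Schwarz inequality gives
\begin{align*}
\E_c\langle X^aY^c\xi,\xi\rangle^2&=\langle P(\xi\otimes\eta),P(\eta\otimes\xi)\rangle\leq\|P(\xi\otimes\eta)\|^2\\
&=\E_c\langle Y^c\xi,\xi\rangle\langle Y^c\eta,\eta\rangle=\E_c\,(-1)^{b(a,c)}\langle Y^c\xi,\xi\rangle^2\,.
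\end{align*}
The average of $(-1)^{b(a,c)}$ over $a$ is $1$ if $b(\cdot,c)=0$, and $0$ otherwise.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ext}]
Suppose that $f$ is a coarse embedding of $\Lambda$ into a real Hilbert space $\cH$. The elements $z_m$ are distinct, so $R_m=\inf_x\|f(x)-f(xz_m)\|$ tends to infinity.

By Elek's theorem, $\Gamma$ is not uniformly locally amenable. So there is $\eps_0>0$ such that for each $m$, the Cayley graph of $\Gamma$ has a nonempty finite subgraph $W$ in which every set $U$ of at most $n_m$ vertices is left by at least $\eps_0|U|$ edges. Fix a large $m$ and such a graph $W$.

Let $N_W$ be the finite group generated by $z_1,\dots,z_m$ and the lamps at the vertices of $W$. Equip it with the uniform probability measure, and let $\pi$ be its representation on $L^2(N_W,\cH)$ by right translations. For $v\in V(W)$, put
$$\xi_v(x)=f(xv)-f(xvz_m)\qquad(x\in N_W)\,.$$
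Then $\pi(z_m)\xi_v=-\xi_v$ and $\|\xi_v\|\geq R_m$. Every term of the energy
$$\cE(\xi)=\sum_{\{u,v\}\in E(W)}\|\xi_u-\xi_v\|^2+\sum_{v\in V(W)}\ \sum_{y\text{ lamp at }v}\|\pi(y)\xi_v-\xi_v\|^2$$
is at most $4$. Hence $\cE(\xi)\leq\delta_m\sum_v\|\xi_v\|^2$, where $\delta_m=(2\Delta+8k)/R_m^2\to0$.

Both sides of this inequality split as sums over the characters of the central subgroup $N_W\cap Z$. Pass to a suitable summand and normalize. We may then assume that $N_W\cap Z$ acts by a character $\chi$ with $\chi(z_m)=-1$, that $\sum_v\|\xi_v\|^2=1$, and that $\cE(\xi)\leq\delta_m$.

Let $b$ be the sum of the forms $b_i$ with $i\leq m$ and $\chi(z_i)=-1$. It satisfies Lemma \ref{forms}(2). If $U\subset V(W)$ is connected and of size $n_m$, then the forms $b_i$ with $i>m$ vanish on $V_U$. So Lemma \ref{unc} applies to $b$ and the operators $\pi(X^a)$, $\pi(Y^c)$ with $a,c\in V_U$.

Put $\zeta_v=\xi_v\otimes\xi_v/\|\xi_v\|$, and $\zeta_v=0$ if $\xi_v=0$. This operation is equivariant, norm preserving and $3$-Lipschitz. So the energy of $\zeta$ for the representation $\pi\otimes\pi$ is at most $9\delta_m$. In $\pi\otimes\pi$ the lamps act as commuting involutions. Their joint eigenspaces are indexed by assignments $\tau$ of signs to the lamps. Let $h(\tau,v)$ be the norm of the $\tau$-component of $\zeta_v$. Then $\|h\|_2=1$ and
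$$\|\nabla h\|_2^2:=\sum_\tau\sum_{\{u,v\}\in E(W)}\big(h(\tau,u)-h(\tau,v)\big)^2\leq9\delta_m\,.$$

Call $v$ {\bf dark} for $\tau$ if all lamps at $v$ have sign $+1$. Let $h'$ be obtained from $h$ by replacing its value with $0$ in the following two cases.

\vi
{\bf Case 1.} The vertex $v$ is not dark for $\tau$. The pair $(\tau,v)$ then contributes at least $4h(\tau,v)^2$ to the energy of $\zeta$. So the sum of $h^2$ over these pairs is at most $9\delta_m/4$.

\vi
{\bf Case 2.} The vertex $v$ lies in a connected subset $U$ of $W$ consisting of $n_m$ vertices dark for $\tau$. For fixed $v$ and $U$, Lemma \ref{unc} gives
$$\sum_{\tau:\ U\text{ is dark}}h(\tau,v)^2=\E_{a,c\in V_U}\big\langle(\pi\otimes\pi)(X^aY^c)\zeta_v,\zeta_v\big\rangle\leq\beta(b,U)\|\xi_v\|^2\,.$$
So the sum of $h^2$ over these pairs is at most $\frac1{2m}$.

\vi
Thus $\|h-h'\|_2\to0$ as $m\to\infty$. Since $\|\nabla(h-h')\|_2^2\leq2\Delta\|h-h'\|_2^2$, it follows that $\|h'\|_2\to1$ and $\|\nabla h'\|_2\to0$.

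On the other hand, all components of the support of $h'(\tau,\cdot)$ have fewer than $n_m$ vertices. So every subset $U$ of this support is left by at least $\eps_0|U|$ edges of $W$. Apply this to the superlevel sets of $h'(\tau,\cdot)^2$, integrate, and use the Cauchy--Schwarz inequality:
$$\eps_0\|h'\|_2^2\leq\sum_\tau\sum_{\{u,v\}\in E(W)}|h'(\tau,u)^2-h'(\tau,v)^2|\leq\sqrt{2\Delta}\,\|\nabla h'\|_2\,\|h'\|_2\,.$$
For large $m$ this is a contradiction.
\end{proof}

\section{Non-embeddability passes to a triangular group}\label{secwr}
Non-embeddability of $\Lambda$ need not pass to its lift, but we can retain it by adding one generator. This use of permutational wreath products is due to Chifan and Ioana \cite{CI} and, for coarse embeddings, to Arzhantseva and Tessera \cite{AT}.
\begin{propo}\label{wr}
If a finitely generated residually $2$ group $\Lambda$ is not coarsely embeddable, then it is a quotient of a triangular group $G$ which is not coarsely embeddable.
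\end{propo}
\begin{proof}
We use the notation of Section \ref{seclift}. Regard $\tilde\Lambda$ as a subgroup of $\prod_iT_{N_i+1}$ that does not change the last coordinates. For $\lambda\in\Lambda$, define $t_\lambda\in\prod_iT_{N_i+1}$ as follows. Its $i$-th component adds $1$ to the last coordinate of $x$ if $(\bar x_1,\dots,\bar x_{N_i})=q_i(\lambda)$, and fixes $x$ otherwise. The elements $t_\lambda$ are distinct and commute with each other.

Let $G$ be generated by the elements $\tilde s$ and $t_1$. Forgetting the last coordinates and reducing modulo $2$ gives a surjection $g\mapsto\bar g$ of $G$ onto $\Lambda$, and
\begin{equation}\label{conj}
g\,t_\lambda\,g^{-1}=t_{\bar g\lambda}\,.
\end{equation}
The kernel $J$ is generated by the $t_\lambda$ and the kernel of $\tilde\Lambda\to\Lambda$. It is abelian by (\ref{conj}) and Lemma \ref{lift}.

Suppose that $f$ is a coarse embedding of $G$. Let $0<\eps\leq1/2$. Using an invariant mean on $J$, put
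$$\kappa(g,g')=\mathop{\mathrm{mean}}_{y\in J}\ \exp\big(-\eps^2\|f(yg)-f(yg')\|^2\big)\,.$$
This kernel is positive definite and $J$-invariant. It is $1$ on the diagonal and at least $1-\eps^2$ on adjacent pairs, and it tends to $0$ as $d(g,g')\to\infty$. Hence there are a unitary representation $\pi$ of $J$ and unit vectors $\xi_g$ such that $\langle\xi_g,\xi_{g'}\rangle=\kappa(g,g')$ and $\pi(y)\xi_g=\xi_{yg}$.

The spectral measure of $\xi_g$ on the dual group $\widehat J$ depends only on $\lambda=\bar g$. We denote it by $\mu_\lambda$. For $s\in S$, the total variation norm satisfies
$$\|\mu_\lambda-\mu_{\lambda s}\|\leq2\|\xi_g-\xi_{g\tilde s}\|\leq3\eps\,.$$
By (\ref{conj}),
$$\int_{\widehat J}\tau(t_{\lambda'})\,d\mu_\lambda(\tau)=\kappa(t_{\lambda'}g,g)=\kappa(g\,t_{\lambda^{-1}\lambda'},g)\,.$$
This is at least $3/4$ if $\lambda=\lambda'$. It is at most $1/4$ if $\lambda^{-1}\lambda'$ lies outside a finite set depending on $\eps$. In the latter case, therefore, $\|\mu_\lambda-\mu_{\lambda'}\|\geq1/2$.

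Let $u_\lambda$ be the square root of the density of $\mu_\lambda$ with respect to a common dominating measure. Then
$$\|u_\lambda-u_{\lambda'}\|_2^2\leq\|\mu_\lambda-\mu_{\lambda'}\|\leq2\|u_\lambda-u_{\lambda'}\|_2\,.$$
Write $u^j_\lambda$ for the vectors obtained with $\eps=2^{-j}$, and consider the map $\lambda\mapsto\bigoplus_{j\geq1}(u^j_\lambda-u^j_1)$. It is $\sqrt3$-Lipschitz. Each summand contributes at least $1/16$ to the squared distance of all sufficiently distant pairs. After scaling, it is a coarse embedding of $\Lambda$, a contradiction.
\end{proof}

\section{Triangular groups act by diffeomorphisms}\label{secsmooth}
In dimension at least $2$ we use nested rotating balls, as Bowen and Franks \cite{BF} did for a single diffeomorphism.
\begin{lemma}\label{ball}
Let $B\subset\R^d$ be an open ball, where $d\geq2$. Let $\Omega\subset T_N$ be finite, $r\geq1$ and $\eps>0$. Then $T_N$ acts faithfully by volume preserving $C^\infty$-diffeomorphisms with compact support in $B$, so that $\|g-\id\|_{C^r}<\eps$ for all $g\in\Omega$.
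\end{lemma}
\begin{proof}
We use induction on $N$, starting with the trivial group $T_0$. We have $T_{N+1}=(T_N\times T_N)\rtimes\Z$. Here $(g_0,g_1)$ maps $(x_1,x')$ to $(x_1,g_{\bar x_1}x')$, while the generator of $\Z$ adds $1$ to $x_1$ and exchanges the two factors.

We may assume that $B$ is the unit ball. Take a smooth function $\theta$ equal to $1$ on $[0,1/2]$ and to $0$ on $[3/4,\infty)$. For an even number $n$, let $\rho$ rotate the first two coordinates of $x\in\R^d$ through the angle $2\pi\theta(|x|)/n$. It is a smooth diffeomorphism, and it preserves volume because it is an isometry of each sphere around the origin.

Choose a ball $B_0$ around $(1/4,0,\dots,0)$ so small that the balls $B_l=\rho^lB_0$, $l\in\Z/n\Z$, are disjoint and lie in $\{|x|<1/2\}$. Let $\iota$ be a faithful action of $T_N$ supported in $B_0$, given by the induction hypothesis. Let $(g_0,g_1)$ act on $B_l$ as $\rho^l\iota(g_{\bar l})\rho^{-l}$, and trivially outside these balls. Since $n$ is even and $\rho^n$ is the identity on $\{|x|<1/2\}$, this is well defined, and conjugation by $\rho$ exchanges $g_0$ and $g_1$.

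Sending the generator of $\Z$ to $\rho$, we get an action of $T_{N+1}$. It is faithful, because $\rho$ has infinite order on $\{|x|>1/2\}$, where $T_N\times T_N$ acts trivially, and $T_N\times T_N$ acts faithfully on $B_0\cup B_1$.

The elements of $\Omega$ act as finitely many products $(g_0,g_1)\rho^a$. First choose $n$ so large that $\|\rho^a-\id\|_{C^r}<\eps$ for all of them. Then choose $\iota$ with all the $\iota(g_0)$ and $\iota(g_1)$ so close to the identity that the products satisfy the same bound.
\end{proof}

On the interval we use the method applied by Farb and Franks \cite{FF} to nilpotent groups, with the equivariant family of maps due to Yoccoz (see \cite{Navas}).
\begin{lemma}\label{interval}
Let $N\geq1$, let $\Omega\subset T_N$ be finite and let $\eps>0$. Then $T_N$ acts faithfully by $C^1$-diffeomorphisms of $[0,1]$ with derivative $1$ at both endpoints, so that $|g'-1|<\eps$ for all $g\in\Omega$.
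\end{lemma}
\begin{proof}
For $x\in\Z^N$, put $l_x=c\,(R+\|x\|_1)^{-N-1}$, where $R$ is large and $c$ makes the sum equal to $1$. Let $I_x$ be the open interval of length $l_x$ with left endpoint $\sum_{y<x}l_y$, for the lexicographic order. These intervals are disjoint and their union has full measure in $[0,1]$. Let $p_x$ be the midpoint of $I_x$, and define $\psi_x:\R\to I_x$ by $\psi_x(t)=p_x+\frac{l_x}{\pi}\arctan(l_xt)$.

Let $g\in T_N$ map $I_x$ to $I_{gx}$ by $\psi_{gx}\circ\psi_x^{-1}$. This is a faithful, order preserving action on the union of the intervals. The derivative of $g$ at $\psi_x(t)$ is
$$\frac{l_x^{-2}+t^2}{l_{gx}^{-2}+t^2}\,.$$
It lies between $1$ and $(l_{gx}/l_x)^2$, and tends to $1$ at the ends of $I_x$. Since $\|gx-x\|_1$ is bounded, $l_{gx}/l_x\to1$ as $\|x\|_1\to\infty$. So the derivative, extended by $1$ outside the intervals, is a positive continuous function on $[0,1]$. Its primitive takes the left endpoint of $I_x$ to $\sum_{y<x}l_{gy}$, the left endpoint of $I_{gx}$. Hence it is a $C^1$-diffeomorphism extending $g$. Finally, $l_{gx}/l_x\to1$ uniformly in $x$ as $R\to\infty$.
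\end{proof}

\begin{propo}\label{smooth}
Every triangular group has faithful actions as in Theorem \ref{main}.
\end{propo}
\begin{proof}
Let $G\leq\prod_iT_{N_i}$ have a finite symmetric generating set $S$, and fix $r$ and $\eps$. Take a chart in which the volume form is the standard one, and infinitely many disjoint balls inside a closed ball of this chart. By Lemma \ref{ball}, let $T_{N_i}$ act faithfully on the $i$-th ball so that the $i$-th components of the generators $s\in S$ satisfy $\|s_i-\id\|_{C^{r+i}}<2^{-i}\eps$. Together these define a faithful, volume preserving action of $G$. The generator $s$ acts as $\id+\sum_i(s_i-\id)$, and the series converges with all its derivatives. So the generators and their inverses are smooth, and they are $\eps$-close to the identity in the $C^r$-norm.

For the interval, place affinely rescaled actions from Lemma \ref{interval} on disjoint subintervals, with $|s_i'-1|<2^{-i}\eps$. The resulting action is $C^1$, and all derivatives at $0$ and $1$ are equal to $1$. So it also gives an action on the circle.
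\end{proof}
\noindent
We can now prove Theorem \ref{main}. The group of Proposition \ref{trinonA} is left-orderable and residually $2$, so Proposition \ref{ext} applies to it. Proposition \ref{wr} then gives a triangular group $G$ which is not coarsely embeddable, and Proposition \ref{smooth} provides its actions. \qed

\section{A remark on the regularity of the actions}
In Lemma \ref{ball}, on $\mathbb{C}^d$ we may use the Hamiltonian twist $\rho(x)=e^{2\pi i\theta(|x|)/n}x$ instead. By Darboux's theorem, $G$ therefore also acts faithfully by smooth symplectomorphisms on every symplectic manifold of positive dimension.

Two cases are not settled here. The construction uses cut-off functions, so it says nothing about real analytic diffeomorphisms. Also, for $N\geq2$, Kopell's lemma (see \cite{Navas}) shows that the action of Lemma \ref{interval} is not conjugate to a $C^2$-action. We do not know whether all finitely generated groups of $C^2$-diffeomorphisms of the circle have Property A. By Ghys and Sergiescu \cite{GS}, a positive answer would cover Thompson's groups $F$ and $T$.

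\end{document}
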